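\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Tubes and sums of independent vectors]{Tubular Neighborhoods of Real Algebraic Varieties and Sums of Independent Random Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Degree bounds for the volume of tubes control the probability that a uniformly distributed point lies close to a real algebraic variety. We show that such bounds hold for every sum of independent random vectors in $\R^n$, with no assumption on densities, moments, or the relative sizes of the summands. If the variety has codimension $s$ and is defined in degree $D$, then the sum is within distance $\e$ of it with probability at most $C_n(D/\sqrt{\lambda})^s$, where $\lambda$ is the least truncated variance at scale $\e$. The dependence on $D$ and $\lambda$ is optimal, and $D^s$ may be replaced by the geometric degree. For sums with random signs we obtain a small-ball form of the Littlewood--Offord theorem for varieties of Grebennikov and Kwan, with the sharp dependence on the degree.
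\end{abstract}

\maketitle

\section{Introduction}
This article extends the degree bounds for tubes around real algebraic varieties from the uniform distribution on a ball to an arbitrary sum $X=X_1+\dots+X_N$ of independent random vectors in $\R^n$. The summands may be discrete or heavy-tailed, and they may live on entirely different scales. Let $\tilde X_i=X_i-X_i'$, where $X_i'$ is an independent copy of $X_i$. We measure the spread of $X$ at scale $\e>0$ by
\begin{equation}\label{eq:lambda}
\lambda:=\min_{\|u\|=1}\ \sum_{i=1}^N \Ex\min\Big\{1,\frac{\ip{\tilde X_i}{u}^2}{\e^2}\Big\}.
\end{equation}

\begin{theorem}\label{th:main}
Let $1\le s\le n$ and $\lambda>0$. Let $V\subseteq\R^n$ be the common zero set of polynomials of degree at most $D$, and suppose that $\dim V\le n-s$. Then
\begin{equation*}
\Prob\{\dist(X,V)\le\e\}\le C_n\Big(\frac{D}{\sqrt\lambda}\Big)^{s}.
\end{equation*}
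If $V$ is the set of real points of a complex variety of pure codimension $s$ and degree $\delta$, then
\begin{equation*}
\Prob\{\dist(X,V)\le\e\}\le C_n\,\delta\,\lambda^{-s/2}.
\end{equation*}
The constant $C_n$ depends only on $n$.
\end{theorem}

Both bounds are optimal up to $C_n$. To see this, let $b\ge4$ be even, let the coordinates of $X$ be independent sums of $b$ random signs, and take $\e=1$, so that $\lambda=b/2$. For $D\le\sqrt b$, the variety given by $x_1,\dots,x_s\in\{2,4,\dots,2D\}$ has degree $D^s$ and contains $X$ with probability at least $c_n(D/\sqrt b)^s$.

A Gaussian vector with covariance $\sigma^2\mathrm{Id}$, written as a sum of many small pieces, has $\lambda$ close to $2\sigma^2/\e^2$. In this case the first bound becomes the familiar $C_n(D\e/\sigma)^s$. For $n=1$ the theorem is Esseen's form of the Kolmogorov--Rogozin inequality. The proof also gives the following probabilistic form of the Schwartz--Zippel lemma.

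\begin{corollary}\label{co:lo}
Suppose that $b\ge1$ disjoint bases of $\CC^n$ can be formed from $a_1,\dots,a_N$, and let $\xi_1,\dots,\xi_N$ be independent random signs. For every variety $W\subseteq\CC^n$ of pure codimension $s\ge1$ and degree $\delta$,
\begin{equation*}
\Prob\{\xi_1a_1+\dots+\xi_Na_N\in W\}\le C_n\,\delta\,b^{-s/2}.
\end{equation*}
\end{corollary}

The bound $O(\lambda^{-s/2})$ holds more generally for sets of codimension $s$ that are definable in an o-minimal structure (Theorem~\ref{th:definable}).

All our results concern a fixed dimension. The proof gives a constant $C_n$ that grows very quickly with $n$. For uniformly distributed points in high dimension, the explicit estimates of \cite{lotz,bale} remain much better.

\subsection{History and applications}
For a point that is uniform in a ball of radius $\sigma$, a bound of order $(D\e/\sigma)^s$ goes back to unpublished work of Ocneanu, reported in \cite{demmel}, and to Wongkew \cite{wongkew}. Lotz \cite{lotz} proved it with explicit constants for smooth complete intersections, and Basu and Lerario \cite{bale} treated all real algebraic sets. See also \cite{zhki} for covering numbers and \cite{lelo} for Pfaffian sets.

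These estimates are the basis of the probabilistic analysis of condition numbers \cite{demmel,bcl}. Demmel \cite{demmel} already discussed a limitation of this approach: actual inputs are discrete, and a discrete distribution can give large mass to a set of small volume. Theorem~\ref{th:main} identifies a large class of distributions for which the volume bound still gives the right order. If a condition number satisfies $\operatorname{cond}(x)\le\|x\|/\dist(x,V)$, then for all $R>0$
\begin{equation*}
\Prob\{\operatorname{cond}(X)\ge R/\e\}\le\Prob\{\|X\|>R\}+C_n(D/\sqrt\lambda)^s .
\end{equation*}

A second line of work begins with the Littlewood--Offord problem. Erd\H os \cite{erdos} bounded the probability that a sum with random signs falls into an interval. Kolmogorov, Rogozin and Esseen treated general summands (see \cite{esseen}), and Hal\'asz \cite{halasz} obtained the exponent $n/2$ for balls in $\R^n$. Fox, Kwan and Spink \cite{fks} began the systematic study of curved sets. Kwan and Sauermann \cite[Conjecture 12.1]{kwsa} conjectured that the probability in Corollary~\ref{co:lo} is $O_{n,\delta}(b^{-s/2})$.

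This conjecture was proved by Grebennikov and Kwan \cite{grkw}, whose paper is the closest to ours. For a fixed irreducible nonlinear variety they obtain an even better exponent, an improvement that the Gaussian example rules out for tubes. Their theorems concern the event that the sum lies exactly on the variety, and the dependence on the degree is not specified. Grebennikov \cite{greb} recently presented optimal bounds for the polynomial Littlewood--Offord problem in any number of variables. These include small-ball estimates for the values of a single polynomial, under a hypothesis on its coefficients. Theorem~\ref{th:main} differs from these results in treating tubes, in every codimension, with the optimal dependence on the degree and for arbitrary summands.

\subsection{Main ideas}
A symmetrization reduces the problem to a sum with random signs whose coefficients form $b\ge c_n\lambda$ bases. We arrange these bases by decreasing size. There are two extreme cases.

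If the bases have comparable sizes, a Fourier estimate shows that $X$ is spread over a region at least of order $\sqrt b$ times larger than a typical basis. The volume bound then applies. If the bases shrink rapidly, $X$ is distributed like a measure on a Cantor set, and volume says nothing. In this case we show that $X$ stays away from every hypersurface of degree $b^{O(1)}$, except with probability smaller than any prescribed power of $1/b$. The proof combines an induction on the dimension, using resultants, with Erd\H os's antichain argument.

In general the bases shrink rapidly in some directions and slowly in others, and these directions may rotate. After discarding all but a fixed proportion of the bases, we find a splitting $\R^n=\R^h\times\R^d$ with one type of behavior on each factor. Grebennikov and Kwan \cite{grkw} use a splitting with a similar purpose, based on decoupling and inverse Littlewood--Offord theory. Ours is metric and comes from singular values.

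We then divide $\R^d$ into cubes $Q$ and consider the shadow on $\R^h$ of the part of $V$ lying over $Q$. With high probability the first component of $X$ is far from the boundaries of all these shadows. The cubes whose shadows contain it can therefore be counted by the volume bound. Crude degree estimates enter only into the exceptional probability, which is why the final dependence on the degree is sharp.

\subsection{Outline}
Section~\ref{se:prel} collects the facts we need from geometry and probability. Section~\ref{se:sums} treats the two extreme cases and constructs the splitting. Section~\ref{se:degree} combines them with the volume bounds and proves the results stated above. The reduction to random signs is proved in the appendix.

\subsection{Notation and terminology}
The closed ball with center $p$ and radius $R$ is $B^n(p,R)$, and $B^n=B^n(0,1)$. We set $T(V,r)=\{x\mid\dist(x,V)\le r\}$ and write $Z(f)$ for the real zero set of a polynomial $f$. For a bounded set $U=-U$ we put $\|u\|_U=\sup_{x\in U}\ip xu$. Matrix norms are operator norms, except for the Frobenius norm $\|\cdot\|_F$.

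A \emph{unit cube} in $\R^d$ is a set $z+[0,1]^d$ with $z\in\mathbb Z^d$. The space $\R^0$ is a single unit cube of volume one. \emph{Random signs} are independent and uniform on $\{-1,1\}$. The symbols $C_n$ and $c_n$ denote positive constants that depend only on $n$ and may change from line to line.

\section{Preliminaries}\label{se:prel}

\subsection{Real algebraic sets}
We use the volume bound in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{bale}}]\label{th:bale}
Let $V\subseteq\R^n$ be defined by polynomials of degree at most $D$, with $\dim V\le n-s$. Then
\begin{equation*}
\frac{\vol\big(T(V,r)\cap B^n(p,R)\big)}{\vol B^n(p,R)}\le4\Big(\frac{4nDr}{R}\Big)^s\Big(1+\frac{(4D+1)r}{R}\Big)^{n-s}.
\end{equation*}
\end{theorem}

We also need two standard complexity bounds.

\begin{lemma}\label{le:complexity}
Let $h+d=n$ and $D\ge1$.
\begin{enumerate}
\item[(a)] If $\deg f\le D$ and $U\subseteq\R^h$ is an open ellipsoid, then $Z(f)\cap U$ has at most $C_nD^h$ connected components.
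\item[(b)] Let $V\subseteq\R^h\times\R^d$ be defined by polynomials of degree at most $D$, and let $Q\subseteq\R^d$ be a unit cube. The boundary of the projection of $V\cap(\R^h\times Q)$ to $\R^h$ lies in $Z(f)$ for some $f\ne0$ of degree at most $(2D)^\gamma$, where $\gamma=\gamma(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is a case of \cite[Theorem 7.30]{bpr}. For (b), define $V$ by a single sum of squares. By quantifier elimination \cite[Theorem 14.16]{bpr}, the projection is a Boolean combination of sign conditions on polynomials whose number and degrees are bounded by a power of $2D$ depending only on $n$. Let $f$ be the product of the nonzero ones.
\end{proof}

\subsection{Transversality}

\begin{lemma}\label{le:transversal}
Let $U\subseteq\R^h$ be open and convex, and let $S$ be a connected $C^2$ hypersurface without boundary that is closed in $U$. Then $S$ has a continuous unit normal field. If a vector $v$ is transversal to $S$ at every point, then no two points of $S$ differ by $v$.
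\end{lemma}

\begin{proof}
Every loop in $U$ is contractible, so its intersection number with $S$ is zero modulo two. In particular, no loop meets $S$ in just one point and crosses it transversally there. If the normal were reversed along some loop in $S$, pushing that loop off $S$ would produce such a loop. This proves the first claim.

Suppose that $x$ and $x+v$ lie in $S$. The segment between them meets $S$ in finitely many points. Passing to two consecutive ones and rescaling $v$, we may assume that it meets $S$ only at its ends. Take a path in $S$ from $x+v$ to $x$. For small $t>0$ its translate by $tv$ lies in $U\setminus S$. Together with the segment from $x+tv$ to $x+v+tv$ it forms a loop that crosses $S$ exactly once, a contradiction.
\end{proof}

\subsection{Concentration functions}
By Sperner's theorem, an antichain in $\{-1,1\}^L$ has probability at most $2^{-L}\binom{L}{\lfloor L/2\rfloor}\le L^{-1/2}$.

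We use two inequalities of Esseen \cite{esseen}; for the first see also \cite[Lemma 7.17]{tavu}. A random vector $Z$ in $\R^d$, $1\le d\le n$, satisfies
\begin{equation}\label{eq:esseen}
\sup_x\Prob\{\|Z-x\|\le2n\}\le C_n\int_{\|u\|\le1/n}\big|\Ex\, e^{i\ip uZ}\big|\,du .
\end{equation}
Independent real random variables $\eta_i$, with symmetrizations $\tilde\eta_i$, satisfy
\begin{equation}\label{eq:rogozin}
\sup_t\Prob\Big\{t\le\sum_i\eta_i\le t+1\Big\}\le C\Big(\sum_i\Ex\min\{1,\tilde\eta_i^2\}\Big)^{-1/2}
\end{equation}
with an absolute constant $C$.

\section{Geometry of random sums}\label{se:sums}

\subsection{Separated scales}
We first consider sums that consist of several blocks, each much finer than the one before.

\begin{definition}
Let $0\le h\le n$. An \emph{$L$-cascade of length $K$} in $\R^h$ consists of finite families of vectors $A_1,\dots,A_K$ and open ellipsoids $U_1,\dots,U_K$ centered at the origin, with the following properties. Here $Y_k=\sum_{a\in A_k}\xi_aa$, and the $\xi_a$ are random signs.
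\begin{enumerate}
\item[(C1)] Each $A_k$ has at most $L^2$ members.
\item[(C2)] For each $k$ and $u\ne0$, at least $L$ members of $A_k$ satisfy $|\ip au|>n\|u\|_{U_k}$.
\item[(C3)] For $k\ge2$ and all choices of signs, $Y_k+U_k\subseteq U_{k-1}$.
\end{enumerate}
We call $\Omega_k=Y_1+\dots+Y_k+U_k$ the $k$-th \emph{cell}.
\end{definition}

By (C3) the cells are nested. The image of an $L$-cascade under a surjective linear map is again an $L$-cascade.

\begin{lemma}\label{le:cascade}
For each integer $\kappa\ge1$ there are $K$ and $L_0$, depending only on $n$ and $\kappa$, with the following property. For every $L$-cascade of length $K$ in $\R^h$ with $L\ge L_0$, and every polynomial $f\ne0$ of degree at most $L^\kappa$,
\begin{equation*}
\Prob\{\Omega_K\cap Z(f)\ne\emptyset\}\le L^{-\kappa}.
\end{equation*}
\end{lemma}

\begin{proof}
Since the cells are nested, $K$ can always be increased. It therefore suffices to find $K$ for each $h$, and we use induction on $h$. For $h=0$ the set $Z(f)$ is empty. Let $h\ge1$, let $K'$ be a length that works for $h-1$ and $2\kappa+3$, and put
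\begin{equation*}
K=K'+2\kappa(h+2)+2.
\end{equation*}
We show that the probability is at most $C_nL^{-2\kappa-1}$ when $f$ is irreducible over $\R$. Summing over the at most $L^\kappa$ irreducible factors then proves the lemma.

Choose closed parallelepipeds $\Pi_k$ centered at the origin with $U_k\subseteq\Pi_k\subseteq n\overline{U_k}$. Let $\mathcal V$ consist of a basis of $\R^h$ and of all vectors $a+w$, where $k\le K$, $a\in A_k$, and $w$ is a vertex of $\Pi_k$. For large $L$ we have $|\mathcal V|\le L^3$. Let $g$ be the product of those derivatives $\partial_vf$, $v\in\mathcal V$, that are not identically zero. As $f$ is irreducible, it does not divide $g$.

Choose linear coordinates in which $f$ contains the monomial $x_h^{\deg f}$. The resultant of $f$ and $g$ with respect to $x_h$ is a nonzero polynomial on $\R^{h-1}$ of degree at most $L^{2\kappa+3}$. It vanishes on the projection of $Z(f)\cap Z(g)$. By the induction hypothesis for the projected cascade,
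\begin{equation}\label{eq:avoid}
\Omega_{K'}\cap Z(f)\cap Z(g)=\emptyset
\end{equation}
except with probability $L^{-2\kappa-3}$.

Fix the signs of the first $K'$ blocks so that \eqref{eq:avoid} holds. Then $Z(f)\cap\Omega_{K'}$ is a smooth hypersurface, closed in $\Omega_{K'}$. By Lemma~\ref{le:complexity}(a) it has at most $C_nL^{\kappa h}$ components. Let $S$ be one of them. For each $v\in\mathcal V$, the sign of $\partial_vf$ is constant on $S$. Consider the convex cone
\begin{equation*}
\mathcal C=\{v\in\R^h\mid\ip v{\nabla f(x)}>0\text{ for all }x\in S\}.
\end{equation*}
By Lemma~\ref{le:transversal}, no two points of $S$ differ by an element of $\mathcal C$.

Let $k>K'$, and let $u$ be the gradient of $f$ at some point of $S$. By (C2) there are $a_1,\dots,a_L\in A_k$ such that, after replacing some of them by their negatives, $\ip{a_i+w}u>0$ for all vertices $w$ of $\Pi_k$. The vectors $a_i+w$ belong to $\mathcal V\cup(-\mathcal V)$, so the same inequalities hold for the gradient at every point of $S$. Hence $a_i+\Pi_k\subseteq\mathcal C$.

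Now fix all signs in the first $k$ blocks except those of $a_1,\dots,a_L$. We claim that the choices of these $L$ signs for which $\Omega_k$ meets $S$ form an antichain. Otherwise there would be a nonempty set $I\subseteq\{1,\dots,L\}$ and $w,w'\in U_k$ such that two points of $S$ differ by
\begin{equation*}
2\sum_{i\in I}a_i+w'-w=2\sum_{i\in I}\Big(a_i+\frac{w'-w}{2|I|}\Big)\in\mathcal C,
\end{equation*}
which is impossible. Thus, given the first $k-1$ blocks, $\Omega_k$ meets $S$ with probability at most $L^{-1/2}$.

The cells are nested, so $\Omega_K$ meets $S$ with probability at most $L^{-(K-K')/2}$. Summing over the components and adding the probability that \eqref{eq:avoid} fails, we get
\begin{equation*}
C_nL^{\kappa h}L^{-\kappa(h+2)-1}+L^{-2\kappa-3}\le C_nL^{-2\kappa-1}.\qedhere
\end{equation*}
\end{proof}

\subsection{Comparable scales}
In the opposite case the sum behaves, at unit resolution, like a random vector with a slowly varying density.

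\begin{lemma}\label{le:local}
Let $1\le d\le n$ and $1\le s\le n$. Let $A_1,\dots,A_{2L}$ be finite families of vectors in $\R^d$, and put $q_j(u)=\sum_{a\in A_j}\ip au^2$. Suppose that
\begin{equation}\label{eq:comparable}
q_L(u)=\|u\|^2,\qquad q_k\le n^2q_j\ \text{ for }j\le k,\qquad q_j\le\sqrt L\,q_k\ \text{ for all }j,k.
\end{equation}
Let $\mathcal Q$ be a set of unit cubes, at most $\Gamma R^{d-s}$ of which meet any given ball of radius $R\ge1$. Then $Z=\sum_j\sum_{a\in A_j}\xi_aa$ satisfies, for every $z\in\R^d$,
\begin{equation*}
\Prob\{\dist(z+Z,Q)\le n\text{ for some }Q\in\mathcal Q\}\le C_n\Gamma L^{-s/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the matrix of the form $\sum_jq_j$. By \eqref{eq:comparable}, its eigenvalues lie between $L/n^2$ and $2L^{3/2}$. We first show that
\begin{equation}\label{eq:density}
\Prob\{\|Z-x\|\le2n\}\le C_n\psi(x),\qquad\psi(x):=\frac{\exp(-\|\Sigma^{-1/2}x\|)}{\sqrt{\det\Sigma}}.
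\end{equation}

Choose $t$ with $\ip t{\Sigma t}=1$ and $\ip tx=\|\Sigma^{-1/2}x\|$. Then $\|t\|\le n$, all $|\ip ta|$ are at most $1$, and $\Ex\,e^{\ip tZ}=\prod_a\cosh\ip ta\le e^{1/2}$. Let $\Prob_t$ be the probability measure with density proportional to $e^{\ip tZ}$. We have
\begin{equation*}
\Prob\{\|Z-x\|\le2n\}\le C_ne^{-\ip tx}\,\Prob_t\{\|Z-x\|\le2n\}.
\end{equation*}
Under $\Prob_t$ the signs are still independent, and for $|\theta|\le1$
\begin{equation*}
\big|\Ex_t\,e^{i\theta\xi_a}\big|=\Big(1-\frac{\sin^2\theta}{\cosh^2\ip ta}\Big)^{1/2}\le e^{-\theta^2/10}.
\end{equation*}

Let $\varphi$ be the characteristic function of $Z$ under $\Prob_t$, and let $\|u\|\le1/n$. If $q_j(u)\le1$ for all $j$, then $|\varphi(u)|\le\exp(-\ip u{\Sigma u}/10)$. Otherwise \eqref{eq:comparable} gives $L^{-1/2}\le q_k(u)\le1$ for all $k>L$, and hence $|\varphi(u)|\le\exp(-\sqrt L/10)$. Therefore
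\begin{equation*}
\int_{\|u\|\le1/n}|\varphi(u)|\,du\le\frac{C_n}{\sqrt{\det\Sigma}}+C_ne^{-\sqrt L/10}\le\frac{C_n}{\sqrt{\det\Sigma}},
\end{equation*}
and \eqref{eq:density} follows from \eqref{eq:esseen}.

Tile $\R^d$ by cubes of side $R=\lceil\sqrt L\rceil$. On each tile, $\psi(\,\cdot-z)$ varies by a factor of at most $C_n$. Each tile contains the centers $x_Q$ of at most $C_n\Gamma R^{d-s}$ cubes $Q\in\mathcal Q$. By \eqref{eq:density}, the probability in question is at most
\begin{equation*}
C_n\sum_{Q\in\mathcal Q}\psi(x_Q-z)\le C_n\Gamma R^{-s}\int_{\R^d}\psi\le C_n\Gamma L^{-s/2}.\qedhere
\end{equation*}
\end{proof}

\subsection{Splitting the space}
We identify a basis of $\R^n$ with the matrix that has its vectors as columns. Call a sequence of bases $M_0,\dots,M_b$ \emph{ordered} if $\|M_j^{-1}M_k\|\le n$ for $j\le k$. In terms of the ellipsoids $E_j=M_jB^n$ this reads
\begin{equation}\label{eq:ordered}
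E_k\subseteq nE_j\qquad(j\le k).
\end{equation}
The matrices $M_j^{-1}M_k$ are unaffected by linear changes of coordinates.

\begin{lemma}\label{le:split}
For each $K\ge1$ there are $c>0$ and $b_0$, depending only on $n$ and $K$, with the following property. For every ordered sequence $M_0,\dots,M_b$ with $b\ge b_0$, there are an arithmetic progression $t_0<\dots<t_{2K+1}$ in $\{0,\dots,b\}$ with step $\ell\ge cb$, and linear coordinates $\R^n=\R^h\times\R^d$ with projections $\pi$ and $\pi'$, such that
\begin{align}
&n^{-1}B^d\subseteq\pi'E_j\subseteq b^{6n}B^d&&(t_0\le j\le t_{2K+1}),\label{eq:slow}\\
&\pi E_{t_i}\subseteq b^{-3}\,\pi E_{t_{i-1}}&&(1\le i\le2K+1).\label{eq:fast}
\end{align}
\end{lemma}

\begin{proof}
Let $\sigma_1(j,k)\ge\dots\ge\sigma_n(j,k)$ be the singular values of $M_k^{-1}M_j$, and set $\sigma_{n+1}=0$. We maintain integers $h,\alpha$ and an interval $[j_0,j_1]$ such that
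\begin{equation*}
\sigma_{h+1}(j_0,j_1)\le b^\alpha .
\end{equation*}
Initially $h=n$, $\alpha=1$, and the interval is $[0,b]$. Put $\ell=\lfloor(j_1-j_0)/(2K+1)\rfloor$ and $t_i=j_0+i\ell$. If $h\ge1$ and $\sigma_h(t_{i-1},t_i)\le b^{\alpha+4}$ for some $1\le i\le2K+1$, repeat with $h-1$, $\alpha+4$ and $[t_{i-1},t_i]$. Otherwise stop. There are at most $n$ repetitions, so at the end $\alpha\le4n+1$ and $\ell\ge cb$.

Choose coordinates in which $E_{j_1}=B^n$ and $E_{j_0}$ has semi-axis $\sigma_i(j_0,j_1)$ along the $i$-th coordinate axis. Let $\R^h$ correspond to the first $h$ coordinates. Write $\|u\|_j=\|u\|_{E_j}=\|M_j^Tu\|$. For $j_0\le j\le j_1$, the inclusions \eqref{eq:ordered} give
\begin{equation}\label{eq:norms}
\|u\|_j\ge\|u\|/n\quad(u\in\R^n),\qquad\|u\|_j\le nb^\alpha\|u\|\quad(u\in0\times\R^d).
\end{equation}
This implies \eqref{eq:slow}.

For \eqref{eq:fast} we may assume $h\ge1$. Put $j=t_{i-1}$ and $k=t_i$. Since the procedure has stopped, there is a subspace $H$ of dimension $h$ on which $\|v\|_j\ge b^{\alpha+4}\|v\|_k$. By \eqref{eq:norms} it is a complement of $0\times\R^d$.

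Given $u\in\R^h\times0$, choose $u'\in0\times\R^d$ with $v=u+u'\in H$. Then $\|u'\|\le\|v\|\le n\|v\|_k$. So both $\|u'\|_j$ and $\|u'\|_k$ are at most $n^2b^\alpha\|v\|_k$, and
\begin{equation*}
\|u\|_j\ge(b^{\alpha+4}-n^2b^\alpha)\|v\|_k,\qquad\|u\|_k\le(1+n^2b^\alpha)\|v\|_k .
\end{equation*}
For large $b$ we get $\|u\|_j\ge b^3\|u\|_k$. The restrictions of these norms to $\R^h\times0$ are the support functions of $\pi E_j$ and $\pi E_k$, so \eqref{eq:fast} follows.
\end{proof}

\section{Degree bounds}\label{se:degree}

\subsection{Thin sets}
Fix $1\le s\le n$. The argument uses only the following two properties of $V$. Both are invariant under affine changes of coordinates.

\begin{definition}
Let $\Gamma\ge1$. A set $V\subseteq\R^n$ is \emph{$\Gamma$-thin} if it is the common zero set of polynomials of degree at most $\Gamma$, and
\begin{equation}\label{eq:thin}
\vol\big(T(AV,r)\cap B^n(p,R)\big)\le\Gamma\,r^sR^{n-s}
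\end{equation}
for all invertible affine maps $A$, all $p\in\R^n$, and all $r,R>0$.
\end{definition}

\begin{lemma}\label{le:thin}
In the first case of Theorem~\ref{th:main} the set $V$ is $C_nD^s$-thin. In the second case it is $C_n\delta$-thin.
\end{lemma}

\begin{proof}
Both hypotheses are affine invariant, so we may take $A=\mathrm{Id}$. In the first case, \eqref{eq:thin} follows from Theorem~\ref{th:bale} if $Dr\le R$, and it is trivial otherwise.

In the second case let $V=W\cap\R^n$, where $W$ has pure dimension $m=n-s$ and degree $\delta$. The variety $W$ is cut out by polynomials of degree at most $\delta$ \cite[Proposition 3]{heintz}, and their real and imaginary parts define $V$. We use two classical facts about $2m$-dimensional volume \cite{chirka}. By Lelong's bound, the part of $W$ in a ball of radius $r$ centered on $W$ has volume at least $\pi^mr^{2m}/m!$. By Wirtinger's formula, the volume of a piece of $W$ is the sum of the volumes of its projections to the coordinate subspaces $\CC^m$, counted with multiplicity. These multiplicities are at most $\delta$ almost everywhere.

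We may assume $r\le R$. Take a maximal $2r$-separated subset of $V\cap B^n(p,2R)$, with $k$ points, say. The open complex balls of radius $r$ around these points are disjoint. They lie in the box given by $|\operatorname{Re}z_j-p_j|\le3R$ and $|\operatorname{Im}z_j|\le r$. Hence
\begin{equation*}
k\,\frac{\pi^mr^{2m}}{m!}\le\binom nm\,\delta\,(12Rr)^m .
\end{equation*}
The real balls of radius $3r$ around the same points cover $T(V,r)\cap B^n(p,R)$. This set therefore has volume at most $C_nkr^n\le C_n\delta\,r^sR^{n-s}$.
\end{proof}

\subsection{Sums with random signs}
We now combine the three lemmas of Section~\ref{se:sums}.

\begin{theorem}\label{th:signs}
Let $V\subseteq\R^n$ be $\Gamma$-thin and let $\e\ge0$. Suppose that $m\ge1$ disjoint bases $M$ with $\e B^n\subseteq MB^n$ can be formed from $a_1,\dots,a_N\in\R^n$. Then
\begin{equation*}
\Prob\{\dist(\xi_1a_1+\dots+\xi_Na_N,V)\le\e\}\le C_n\Gamma m^{-s/2}.
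\end{equation*}
\end{theorem}

\begin{proof}
Put $b=\lfloor(m-1)/n\rfloor$. We may assume that $b$ is large in terms of $n$ and that $\Gamma\le b^n$, since otherwise there is nothing to prove. Let $G=\e B^n$. The event to be estimated is that the sum lies in $V+G$. We keep the letters $V$ and $G$ for the images of these sets under changes of coordinates.

\smallskip\noindent\emph{Step 1: Ordering the bases.}
Choose $M_0,\dots,M_b$ in turn, each consisting of $n$ unused vectors whose determinant has the largest possible absolute value. When $M_j$ is chosen, fewer than $m$ vectors have been used. So one of the given bases $M$ is still intact, and $M_j$ is invertible. By Cramer's rule, each vector available at that moment has coordinates in $[-1,1]$ with respect to $M_j$. The sequence is therefore ordered, and $\|M_j^{-1}M\|\le n$ gives
\begin{equation}\label{eq:G}
G\subseteq nE_j\qquad(0\le j\le b).
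\end{equation}
Let $\zeta_j\in\{-1,1\}^n$ be the vector of signs attached to $M_j$. Note that $M_j\zeta_j\in\sqrt nE_j$.

Take $\gamma$ from Lemma~\ref{le:complexity}, and an integer $\kappa=\kappa(n)$ with
\begin{equation*}
b^{\kappa/2}\ge\max\{(2b^n)^\gamma,\,b^{10n^2}\}\qquad\text{for all }b\ge2.
\end{equation*}
Let $K$ be given by Lemma~\ref{le:cascade}, and apply Lemma~\ref{le:split} with this $K$. Then $\ell\ge c_nb\ge\sqrt b$.

\smallskip\noindent\emph{Step 2: A cascade in $\R^h$.}
For $1\le k\le K$, let $J_k$ be the set of indices $j$ with $t_{2k-2}<j\le t_{2k-1}$. Let $A_k$ consist of the images under $\pi$ of the columns of the $M_j$ with $j\in J_k$. Let $U_k$ be the interior of $b^2\pi E_{t_{2k}}$. We check that this is an $\ell$-cascade.

Condition (C1) holds because $n\ell\le\ell^2$. For $u\ne0$ in $\R^h$, each $M_j$ with $j\in J_k$ has a column $a$ with
\begin{equation*}
|\ip{\pi a}u|\ge n^{-1/2}\|u\|_{\pi E_j}\ge n^{-3/2}\|u\|_{\pi E_{t_{2k-1}}}\ge n^{-3/2}\,b\,\|u\|_{U_k},
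\end{equation*}
by \eqref{eq:ordered} and \eqref{eq:fast}. This gives (C2). The same two inclusions show that $Y_k+U_k\subseteq(n^2b+1)\,\pi E_{t_{2k-2}}\subseteq U_{k-1}$ for $k\ge2$, which is (C3).

Put $Y=\sum_{k}\sum_{j\in J_k}M_j\zeta_j$. The last cell of the cascade is $\Omega_K=\pi Y+U_K$.

\smallskip\noindent\emph{Step 3: Comparable scales in $\R^d$.}
Consider the quadratic forms $q_j(u)=\|u\|_{\pi'E_j}^2$ on $\R^d$ for $t_{2K}\le j\le t_{2K+1}$. By \eqref{eq:slow}, the ratio of any two of their determinants is at most $b^{13n^2}$. Put $L=\lfloor\ell/(104n^2)\rfloor$. Among $52n^2$ consecutive intervals of length $2L$ in this range, there is one, say $[j_*,j_*+2L]$, with
\begin{equation*}
\det q_{j_*}\le b^{1/4}\det q_{j_*+2L}.
\end{equation*}
By \eqref{eq:ordered}, the eigenvalues of $q_{j_*}$ relative to $q_{j_*+2L}$ are at least $n^{-2}$. Hence they are at most $n^{2n}b^{1/4}$. Using \eqref{eq:ordered} again, we get
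\begin{equation*}
q_j\le n^{2n+4}b^{1/4}q_k\le\sqrt L\,q_k
\end{equation*}
for all $j,k$ in this interval.

Change coordinates in $\R^d$ so that $\pi'E_{j_*+L}=B^d$. The forms $q_{j_*+1},\dots,q_{j_*+2L}$ now satisfy \eqref{eq:comparable}. By \eqref{eq:slow}, the change of coordinates multiplies lengths by at most $n$. Put $Z=\sum_{j_*<j\le j_*+2L}M_j\zeta_j$. From \eqref{eq:ordered}, \eqref{eq:slow} and \eqref{eq:G} we obtain, for all choices of signs,
\begin{equation}\label{eq:ranges}
\pi(Z+G)\subseteq U_K,\qquad\pi'G\subseteq nB^d,\qquad\pi'(Y+Z+G)\subseteq b^{8n}B^d .
\end{equation}

The vectors $Y$ and $Z$ are independent. We fix all signs that occur in neither of them, which only translates $V$. It remains to bound $\Prob\{Y+Z\in V+G\}$.

\smallskip\noindent\emph{Step 4: Shadows.}
Let $\mathcal Q$ be the set of unit cubes that meet $b^{8n}B^d$, so that $|\mathcal Q|\le b^{9n^2}$. For $Q\in\mathcal Q$ let
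\begin{equation*}
S_Q=\pi\big(V\cap(\R^h\times Q)\big).
\end{equation*}
By Lemma~\ref{le:complexity}(b), the boundary of $S_Q$ lies in the zero set of a nonzero polynomial of degree at most $\ell^\kappa$. By Lemma~\ref{le:cascade}, the cell $\Omega_K$ meets one of these boundaries with probability at most $b^{9n^2}\ell^{-\kappa}\le b^{-n}$.

Fix a value of $Y$ for which this does not happen. Being connected, $\Omega_K$ is either contained in $S_Q$ or disjoint from it, for each $Q\in\mathcal Q$. Let
\begin{equation*}
\mathcal Q_Y=\{Q\in\mathcal Q\mid\Omega_K\subseteq S_Q\}.
\end{equation*}
Suppose that $Y+Z\in V+G$, and take $v\in V\cap(Y+Z+G)$. By \eqref{eq:ranges}, we have $\pi v\in\Omega_K$ and $\pi'v\in Q$ for some $Q\in\mathcal Q$. Thus $\Omega_K$ meets $S_Q$, and so $Q\in\mathcal Q_Y$. We have shown that
\begin{equation}\label{eq:implies}
Y+Z\in V+G\quad\Longrightarrow\quad\dist(\pi'Y+\pi'Z,Q)\le n\ \text{ for some }Q\in\mathcal Q_Y .
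\end{equation}

\smallskip\noindent\emph{Step 5: Counting cubes.}
Let $p\in\R^d$ and $R\ge1$. Let $A$ be an invertible affine map that acts only on the factor $\R^h$ and takes $\Omega_K$ to the open ball $\Omega$ of radius $R$ around the origin. For each $Q\in\mathcal Q_Y$ we have
\begin{equation*}
\Omega\times Q\subseteq T(AV,\sqrt n).
\end{equation*}
These sets have disjoint interiors and volume at least $c_nR^h$. If $Q$ meets $B^d(p,R)$, then $\Omega\times Q$ lies in the ball of radius $(2+\sqrt n)R$ around $(0,p)$. By \eqref{eq:thin}, the number of such cubes in $\mathcal Q_Y$ is at most
\begin{equation*}
C_n\Gamma R^{n-s-h}=C_n\Gamma R^{d-s}.
\end{equation*}

If $d=0$, letting $R\to\infty$ shows that $\mathcal Q_Y$ is empty. If $d\ge1$, Lemma~\ref{le:local} applies to $\pi'Z$ and $\mathcal Q_Y$. In both cases \eqref{eq:implies} gives
\begin{equation*}
\Prob\{Y+Z\in V+G\}\le b^{-n}+C_n\Gamma L^{-s/2}.
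\end{equation*}
Since $L\ge c_nm$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:lo}]
Regard the $nb$ vectors of the given bases as elements of $\R^{2n}$. Repeatedly remove a real basis of the real span of the remaining vectors. Before each of the first $\lceil b/(2n)\rceil$ removals one of the given bases is intact, so the real span generates $\CC^n$ over $\CC$. These spans decrease, and their dimensions lie between $n$ and $2n$. One of them, $E$, therefore occurs at least $b/(2n(n+1))$ times.

Identify $E$ with $\R^r$, and fix the signs of all vectors outside the bases of $E$ just found. Let $x$ be their contribution to the sum. The inclusion $E\subseteq\CC^n$ extends to a surjective complex linear map $\phi\colon\CC^r\to\CC^n$, and $\phi^{-1}(W-x)$ has pure codimension $s$ and degree $\delta$. Apply Lemma~\ref{le:thin} and Theorem~\ref{th:signs}, with $\e=0$, to its real points.
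\end{proof}

\subsection{General summands}
The passage to arbitrary distributions rests on the next lemma, which is proved in the appendix.

\begin{lemma}\label{le:reduction}
Suppose that the $X_i$ are bounded and that $\lambda\ge C_n$. There is an invertible linear map $A$ with $\|A\|\le1/\e$ such that $AX$ has the distribution of $x+\sum_j\xi_ja_j$. Here $x$ and the $a_j$ are finitely many random vectors, jointly independent of the random signs $\xi_j$. With probability at least $1-e^{-c_n\lambda}$, the $a_j$ contain at least $c_n\lambda$ disjoint bases $M$ with $B^n\subseteq MB^n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Replace $X_i$ by $0$ whenever $\|X_i\|>R$. As $R\to\infty$, both $\lambda$ and the probability in question converge to their original values. We may thus assume that the $X_i$ are bounded. We may also assume that $\lambda$ is large.

By Lemma~\ref{le:thin}, the set $V$ is $\Gamma$-thin with $\Gamma=C_nD^s$ or $\Gamma=C_n\delta$, respectively. With $A$ as in Lemma~\ref{le:reduction}, the inequality $\dist(X,V)\le\e$ implies $\dist(AX,AV)\le1$. Condition on $x$ and the $a_j$, and apply Theorem~\ref{th:signs} to the $\Gamma$-thin set $AV-x$. This gives
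\begin{equation*}
\Prob\{\dist(X,V)\le\e\}\le e^{-c_n\lambda}+C_n\Gamma\lambda^{-s/2}\le C_n\Gamma\lambda^{-s/2}.\qedhere
\end{equation*}
\end{proof}

\subsection{Definable sets}
If the dependence on $V$ is not tracked, polynomials are not needed. The following result covers all semialgebraic sets, as well as sets built from the exponential function, such as the decision boundaries of sigmoid networks studied in \cite{lelo}. We refer to \cite{vddm} for the standard properties of definable sets.

\begin{theorem}\label{th:definable}
Let $V\subseteq\R^n$ be definable in an o-minimal expansion of the real field, with $\dim V\le n-s$. There is a constant $C_V$ such that, for all $X$ and $\e$ as in Theorem~\ref{th:main},
\begin{equation*}
\Prob\{\dist(X,V)\le\e\}\le C_V\,\lambda^{-s/2}.
\end{equation*}
\end{theorem}

\begin{proof}
We may assume that $V$ is closed. The intersections of affine images of $V$ with balls and affine subspaces form a definable family, so they have a bounded number of components. The covering estimates of \cite[Chapter 5]{yoco} then give \eqref{eq:thin} with some $\Gamma=\Gamma(V)$.

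Apart from \eqref{eq:thin}, the algebraic structure of $V$ was used only to apply Lemma~\ref{le:cascade} to the boundaries of the shadows $S_Q$. For each $h$, these boundaries belong to one definable family of closed subsets of $\R^h$ of dimension less than $h$. It therefore suffices to prove Lemma~\ref{le:cascade} with $Z(f)$ replaced by a member $F$ of such a family, where $K$ and $L_0$ may depend on the family.

We follow the same induction. For $h=0$ the set $F$ is empty. For $h\ge1$, let $F^\circ$ be the set of points of $F$ near which $F$ is a $C^2$ hypersurface. For $v\in\R^h$, let $F_v$ be the boundary in $F^\circ$ of the set of points at which $v$ is tangent to $F$. The sets $F\setminus F^\circ$ and $F_v$ have dimension at most $h-2$. The closures of their projections to $\R^{h-1}$ form a definable family to which the induction hypothesis applies. Let $K'$ be the length it gives for the exponent $\kappa+4$, put $K=K'+2\kappa+2$, and define $\mathcal V$ as before.

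Except with probability $2L^{-\kappa-1}$, the cell $\Omega_{K'}$ avoids $F\setminus F^\circ$ and all $F_v$ with $v\in\mathcal V$. In that case $F\cap\Omega_{K'}$ is a hypersurface, closed in $\Omega_{K'}$, with a bounded number of components. By Lemma~\ref{le:transversal}, each component $S$ has a continuous unit normal field $\nu$. Every $v\in\mathcal V$ is tangent to $S$ everywhere or nowhere, so the sign of $\ip v\nu$ is constant on $S$. The antichain argument now applies with $\nu$ in place of $\nabla f$. It shows that $\Omega_K$ meets $S$ with probability at most $L^{-\kappa-1}$. Summing over the components completes the induction.
\end{proof}

\section*{Appendix}
We prove the reduction to random signs. The normalization in its first step is a regularized form of Forster's radial isotropic position \cite{forster}. The same equation defines M-estimators of scatter in statistics \cite{kety}.

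\begin{proof}[Proof of Lemma~\ref{le:reduction}]
By scaling we may assume $\e=1$. Put $\mu=\lambda/(4n)$, and for positive definite matrices $P$ define
\begin{equation*}
\Phi(P)=\sum_i\Ex\log\big(1+\ip{\tilde X_i}{P\tilde X_i}\big)-\mu\log\det P .
\end{equation*}
Let $\Lambda$ and $\Lambda'$ be the largest and smallest eigenvalues of $P$, and let $w$ be a unit eigenvector for $\Lambda$. We have $\log(1+\Lambda t)\ge\min\{1,t\}\log(1+\Lambda)$ for $t\ge0$. Taking $t=\ip{\tilde X_i}w^2$ and using \eqref{eq:lambda}, we get
\begin{equation*}
\Phi(P)\ge(\lambda-n\mu)\log(1+\Lambda)+\mu\log\frac{1+\Lambda}{\Lambda'} .
\end{equation*}
The right side tends to infinity if $\Lambda\to\infty$ or $\Lambda'\to0$, so $\Phi$ has a minimizer $P$. Put $A=P^{1/2}$ and $W_i=A\tilde X_i$. The vanishing of the derivative of $\Phi$ at $P$ says that
\begin{equation*}
\sum_iR_i=\mu\,\mathrm{Id},\qquad R_i:=\Ex\,\frac{W_iW_i^T}{1+\|W_i\|^2}.
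\end{equation*}
If $\Lambda\ge1$, then $\|W_i\|^2\ge\ip{\tilde X_i}w^2$, and taking traces gives $n\mu\ge\lambda/2$. This is false, so $\|A\|<1$.

Next we group the summands. Let $\rho_0\ge8n$ be a constant depending on $n$, to be chosen below. Put $m=\lfloor\mu/\rho_0\rfloor$ and $\rho=\mu/m\ge\rho_0$. Assign the indices $i$ independently and uniformly to $m$ groups. Since $\|R_i\|_F\le\tr R_i\le1$, each group $I$ satisfies
\begin{equation*}
\Ex\,\Big\|\sum_{i\in I}R_i-\rho\,\mathrm{Id}\Big\|_F^2\le\frac1m\sum_i\tr R_i=n\rho .
\end{equation*}
Call $I$ good if all eigenvalues of $\sum_{i\in I}R_i$ are at least $\rho/2$. By Chebyshev's inequality, a group fails to be good with probability at most $4n/\rho\le1/2$. We fix a partition with at least $m/2$ good groups.

For each group let $S_I=A\sum_{i\in I}X_i$, let $S_I'$ be an independent copy, and put
\begin{equation*}
a_I=\frac{S_I-S_I'}2,\qquad x=\sum_I\frac{S_I+S_I'}2 .
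\end{equation*}
The sign $\xi_I$ selects one of $S_I$ and $S_I'$, so $x+\sum_I\xi_Ia_I$ has the distribution of $AX$. If $I$ is good and $u$ is a unit vector, then
\begin{equation*}
\sum_{i\in I}\Ex\min\{1,\ip{W_i}u^2\}\ge\sum_{i\in I}\ip u{R_iu}\ge\frac{\rho_0}2 .
\end{equation*}
Conditioning on $S_I'$ and applying \eqref{eq:rogozin}, we can choose $\rho_0$ so that
\begin{equation*}
\Prob\{|\ip{a_I}u|\le\sqrt n\}\le\frac1{2n}.
\end{equation*}

Form $\lfloor m/(2n)\rfloor$ disjoint $n$-tuples of good groups. Within a tuple, apply the last inequality to each $a_I$, conditionally on the other $n-1$ vectors and with $u$ orthogonal to them. With probability at least $1/2$, every vector of the tuple is at distance greater than $\sqrt n$ from the span of the others. In that case the tuple is a basis $M$, and the rows of $M^{-1}$ have length less than $1/\sqrt n$. Hence $B^n\subseteq MB^n$.

The tuples are independent, and their number is at least $c_n\lambda$. By Hoeffding's inequality, at least a quarter of them have this property, except with probability $e^{-c_n\lambda}$.
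\end{proof}

\end{document}
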